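\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newenvironment{proof}{\par\noindent{\em Proof:\ }}{~\rule{2mm}{2mm}\par\bigskip}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\bS}{{\bf S}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\TT}{{\mathbb T}}

\begin{document}
\thispagestyle{empty}
\begin{center}
{\LARGE\bf Bose-Einstein Condensation Implies\\ \medskip
Superfluidity in Half-Filled Lattice Gases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent
We study the response to twisted boundary conditions of the quantum XXZ model
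in a periodic box of side $L$, in dimensions $d\ge2$. For spin $1/2$ this is
the half-filled gas of hard-core bosons with nearest neighbour repulsion.
Bose-Einstein condensation has long been proved for the hard-core gas, but a
lower bound on its superfluid density has been missing. We prove that a twist
$\phi$ raises the free energy by at least $(n_0/2-o(1))|\phi|^2L^{d-2}$ on the
whole torus of gauge parameters, where $n_0$ is the smallest condensate density
of an equilibrium state. Thus the superfluid density is at least the condensate
density. The result holds at all temperatures for $d\ge3$ and in the ground
state for $d=2$, and its constant cannot be improved. For the XY model we bound
$n_0$ explicitly, so that the hard-core gas is superfluid in the ground state
for $d\ge2$ and at low temperatures for $d\ge3$. We also show that long-range
order forces a positive helicity modulus at zero twist. This covers the spin
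stiffness of the Heisenberg antiferromagnet. The proofs rest on reflection
positivity and control fluctuations by double commutators, which also appear in
Koma's treatment of quantum Hall systems.
\bigskip
\hrule
\bigskip
\noindent
{\bf KEY WORDS:} Superfluid density; Bose-Einstein condensation; twisted
boundary conditions; spin stiffness; reflection positivity.
\newpage
\tableofcontents
\newpage

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The dependence of the energy on a twist in the boundary conditions is the
standard test for ideal transport. Byers and Yang \cite{BY} used it to explain
flux quantization, Kohn \cite{Kohn} to distinguish conductors from insulators,
and Fisher, Barber and Jasnow \cite{FBJ} to define the superfluid density
$\rho_s$. In a periodic box of side $L$ in $d$ dimensions, a twist $\phi$ is
expected to cost the free energy $\rho_s|\phi|^2L^{d-2}/2$, and the fluid is
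called superfluid if $\rho_s>0$. Bose-Einstein condensation is a different
property, defined by long-range order \cite{PO}. Josephson's relation
\cite{Josephson} connects the two, but it presupposes the hydrodynamic form of
the correlations. Whether condensation implies superfluidity in an interacting
gas of macroscopic size is therefore a question in its own right.

The natural test case is the half-filled lattice gas of hard-core bosons, which
is equivalent to the spin-$1/2$ XY model \cite{MM}. Here condensation is a
theorem. Dyson, Lieb and Simon \cite{DLS} proved it at low temperatures for
$d\ge3$, by extending the infrared bounds of Fr\"ohlich, Simon and Spencer
\cite{FSS} to quantum spins. Kennedy, Lieb and Shastry \cite{KLS} proved it in
the ground state for all $d\ge2$. A staggered potential was added in
ref.~\cite{ALSSY}. Simulations also show a positive superfluid density
\cite{SH}, but these theorems do not give one.

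Upper bounds on $\rho_s$ follow from trial states \cite{Leggett}. Lower bounds
are harder. Perturbation theory expresses $\rho_s$ as a difference of two terms
of the same order, and the cost $L^{d-2}$ of a finite twist is smaller even than
the surface corrections to the free energy. Positive results are available for
spin chains \cite{SS,BM}, for dilute gases in the Gross-Pitaevskii limit
\cite{LSY}, and for classical spins (see, e.g., ref.~\cite{Chayes}). Tomboulis
and Yaffe \cite{TY} found an inequality which compares correlations with the
ratio of the twisted and untwisted partition functions; see also
ref.~\cite{Kanazawa}. From long-range order it yields a twist cost of order one,
which is short of $L^{d-2}$ for $d\ge3$. To our knowledge, neither the superfluid
density of the hard-core gas nor the spin stiffness of the quantum Heisenberg
antiferromagnet has been proved positive in the infinite volume limit in any
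dimension $d\ge2$.

Our question is suggested by Koma's analysis \cite{Koma} of the opposite situation, a
quantum Hall system with a spectral gap. There the linear response contains a
term which grows linearly in time. Koma observed that its coefficient, the
acceleration coefficient, is a derivative on the torus of gauge parameters. Its
integral can thus be evaluated when its pointwise value cannot, and its mean over
the torus is zero. He also combined the gap with a double commutator, following
Horsch and von der Linden \cite{HvL}, to reduce the fluctuation of an extensive
operator from the square of the volume to the volume.\footnote{See
ref.~\cite{KT} for the use of double commutators in ordered phases, and
ref.~\cite{Watanabe} for later pointwise estimates in gapped systems.}

In this paper we consider a gapless system, and show that the response
does not vanish. A weighted integral of the same coefficient over a part of the
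gauge torus is a free energy difference, and we bound this difference from below by
double commutators and by Gaussian domination, in a form which
compares the twisted system with the untwisted one.

The results, stated precisely in Section~\ref{sec:model}, are these. Let
$F_L(\phi)$ be the free energy of the twisted system, and let $n_0$ be the
smallest condensate density of a translation invariant equilibrium state. Then
\begin{equation}
\liminf_{L\to\infty}\frac{F_L(\phi)-F_L(0)}{L^{d-2}}\ge\frac12n_0|\phi|^2
\label{intro1}
\end{equation}
for all $\phi\in[-\pi,\pi]^d$. In short, $\rho_s\ge n_0$. No smallness of the
temperature is needed. For the XY model of spin $S$ in the ground state we show
$n_0\ge S(S-0.471)$, which is positive for every $S$, and this persists at low
temperatures for $d\ge3$. At positive temperature we also bound the second
derivative at zero twist. If $\sigma^2$ is the long-range order parameter of the
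untwisted system, then
\begin{equation}
L^{2-d}\,\frac{\partial^2F_L}{\partial\phi_1^2}(0)\ge\frac{\sigma^4}{64S^2}
\label{intro2}
\end{equation}
for large $L$. This applies to the Heisenberg antiferromagnet as well.

The mechanism is simple. Gaussian domination says that a source field can lower
the twisted free energy below $F_L(0)$ only by a definite amount. We measure the
spin field with finite accuracy, and then choose the source according to the
outcome. This turns the linear response bound into a bound on the weight of each
Fourier mode. The measurement costs an energy given by a double commutator, and
an entropy given by the information gained. Since the twist removes the zero mode
of the Laplacian, the condensate must sit in a mode of stiffness at least about
$|\phi|^2/L^2$, which gives (\ref{intro1}).

Two limitations should be noted. Reflection positivity restricts us to half
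filling. Also, (\ref{intro2}) needs a temperature above the order $L^{-d}$. At
zero temperature we bound the acceleration coefficient averaged over any fixed
window around $\phi=0$, not its value at that point.

The plan is as follows. Section~\ref{sec:model} contains the definitions and the
theorems. Twisted Gaussian domination is proved in Section~\ref{sec:GD}, and the
double commutator estimate in Section~\ref{sec:DC}. We derive (\ref{intro1}) in
Section~\ref{sec:torus}, the bound on $n_0$ in Section~\ref{sec:XY}, and
(\ref{intro2}) in Section~\ref{sec:origin}. Two appendices treat an entropy
inequality and an integral.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The model and the main results}
\label{sec:model}

Let $\Lambda=({\mathbb Z}/L{\mathbb Z})^d$ with $d\ge2$ and $L\ge4$ even, and put
$V=L^d$. Each site carries spin operators $S^1_x,S^2_x,S^3_x$ of magnitude
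$S\in\{1/2,1,3/2,\ldots\}$. We write $\bS_x=(S^1_x,S^2_x)$ for the planar part,
and $R(a)$ for the rotation of the plane by the angle $a$. For $\phi$ in the gauge
torus $\TT=[-\pi,\pi]^d$, the Hamiltonian is
\begin{equation}
H(\phi)=\sum_{x\in\Lambda}\sum_{i=1}^d
\left[-\bS_x\cdot R(\phi_i/L)\bS_{x+e_i}+\Delta\,S^3_xS^3_{x+e_i}\right],
\qquad\Delta\ge0,
\label{Ham}
\end{equation}
where $e_i$ are the unit lattice vectors. The XY model has $\Delta=0$. For
$\Delta=1$, a rotation of one sublattice turns $H(0)$ into the Heisenberg
antiferromagnet. For $S=1/2$, the operators $b_x=S^1_x-iS^2_x$ describe hard-core
bosons, and the summand in (\ref{Ham}) is
\[
-\tfrac12\left(e^{-i\phi_i/L}b_x^\dagger b_{x+e_i}+{\rm h.c.}\right)
+\Delta\left(b_x^\dagger b_x-\tfrac12\right)
\left(b_{x+e_i}^\dagger b_{x+e_i}-\tfrac12\right).
\]

Let $T\ge0$ be the temperature and $\cS(\rho)=-\Tr\rho\log\rho$. For a
self-adjoint operator $K$ we define
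\begin{equation}
\cF_K(\rho)=\Tr\rho K-T\cS(\rho),\qquad F[K]=\min_\rho\cF_K(\rho),
\end{equation}
the minimum being over all density matrices. Thus $F[K]=-T\log\Tr e^{-K/T}$, and
for $T=0$ it is the lowest eigenvalue. Put $F_L(\phi)=F[H(\phi)]$. This function
is $2\pi$-periodic in each $\phi_i$ by gauge invariance. The Gibbs state at $T=0$
means the uniform mixture of the ground states.

The superfluid density at the twist $\phi\in\TT\setminus\{0\}$ is
\begin{equation}
\rho_s(T,\phi)=\liminf_{L\to\infty}
\frac{2\,[F_L(\phi)-F_L(0)]}{|\phi|^2L^{d-2}}.
\label{defrhos}
\end{equation}
With this normalization, free bosons with the same hopping amplitude at $T=0$
would have $\rho_s$ equal to their density.

Let $\cG_T$ be the set of translation invariant equilibrium states on
${\mathbb Z}^d$. These are the translation invariant states which minimize the
energy density of $H(0)$ minus $T$ times the entropy density. The minimum equals
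$\lim_LF_L(0)/V$; see Section~6.2 of ref.~\cite{BR}. The condensate density of
$\omega\in\cG_T$, and that of the model, are
\begin{equation}
n_0(\omega)=\lim_{Q\uparrow{\mathbb Z}^d}\frac1{|Q|^2}\sum_{x,x'\in Q}
\omega(\bS_x\cdot\bS_{x'}),\qquad n_0(T)=\inf_{\omega\in\cG_T}n_0(\omega),
\label{defn0}
\end{equation}
where $Q$ runs through cubes. If $\cG_T$ consists of the rotations of one ergodic
state $\omega$ and their mixtures, then $n_0(T)$ is the familiar
$|\omega(S^1_0-iS^2_0)|^2$.\footnote{The infimum allows for phase coexistence,
where the twisted system may pass into a phase without planar order. This is what
one expects for $\Delta=1$, since the order parameter can turn into the third
direction. That case is covered by Theorem~\ref{thm:origin}.}

Planar order is absent in two dimensions at $T>0$, so we work under the following
condition.

\begin{assumption}
\label{ass}
The temperature is fixed, and either $d\ge3$ and $T\ge0$, or $d=2$ and $T=0$.
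\end{assumption}

\begin{theorem}
\label{thm:main}
Under Assumption~\ref{ass}, for every $S$, every $\Delta\ge0$ and every
$\phi\in\TT\setminus\{0\}$,
\begin{equation}
\rho_s(T,\phi)\ge n_0(T).
\end{equation}
\end{theorem}
We prove this in Section~\ref{sec:torus}.

To state the explicit bound, let $y(k)=d^{-1}\sum_i\cos k_i$ and
$y_+=\max\{y,0\}$, and let $dk$ be the normalized measure on the Brillouin zone.
For $d\ge3$ the constant
\begin{equation}
K_d=\frac1d\left[\log(2S+1)+\int\frac{y_+(k)}{1-y(k)}\,dk\right]
\end{equation}
is finite. For $d=2$ and $T=0$ we read $K_dT$ as zero.

\begin{theorem}
\label{thm:XY}
Let $\Delta=0$. Under Assumption~\ref{ass},
\begin{equation}
n_0(T)\ge S(S-0.471)-K_dT.
\label{XYbound}
\end{equation}
\end{theorem}
The calculation in Section~\ref{sec:XY} follows Kennedy, Lieb and Shastry
\cite{KLS}. The new point is that it applies to every state in $\cG_T$, including
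those which are not limits of untwisted periodic Gibbs states.

\begin{coro}
\label{coro:SF}
The half-filled hard-core Bose gas {\rm(}$S=1/2$, $\Delta=0${\rm)} is superfluid.
For every $\phi\in\TT\setminus\{0\}$ one has $\rho_s(0,\phi)\ge0.0145$ if $d\ge2$,
and $\rho_s(T,\phi)\ge0.0145-K_dT$ if $d\ge3$.
\end{coro}

The constant one in Theorem~\ref{thm:main} is optimal. Take the untwisted Gibbs
state as a trial state for $H(\phi)$. It carries no current, by symmetry, and so
$\rho_s\le S(S+1)$. Hence, for $\Delta=0$ and $T=0$,
\begin{equation}
S(S-0.471)\le n_0(0)\le\rho_s(0,\phi)\le S(S+1),
\end{equation}
and the ratio $\rho_s/n_0$ tends to one as $S\to\infty$. For $S=1/2$ and $d=2$,
the numerical values are $\rho_s\approx0.27$ and $n_0\approx0.19$ \cite{SH}.

Next consider the stiffness as a function of a twist in the first direction,
\begin{equation}
\gamma_L(\varphi)=L^{2-d}\frac{d^2}{d\varphi^2}F_L(\varphi e_1).
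\end{equation}
At $T=0$ the derivative is taken in the sense of distributions. Where the ground
state is isolated, $\gamma_L$ is the counterpart of the acceleration coefficient
of ref.~\cite{Koma}, that is, Kohn's Drude weight. At $T>0$, $\gamma_L(0)$ is the
helicity modulus. The mean of $\gamma_L$ over a full period is zero. In contrast,
integrating by parts twice, Theorem~\ref{thm:main} gives
\begin{equation}
\liminf_{L\to\infty}\frac1{\varphi_0^2}\int_{-\varphi_0}^{\varphi_0}
(\varphi_0-|\varphi|)\,\gamma_L(\varphi)\,d\varphi\ge n_0(T)
\quad\mbox{for }0<\varphi_0\le\pi.
\end{equation}

At positive temperature this average can be removed. Let $\langle\cdots\rangle$
be the Gibbs expectation for $H(0)$, and put
\begin{equation}
\sigma_L^2=\frac1{V^2}\Big\langle\Big(\sum_{x\in\Lambda}S^1_x\Big)^2\Big\rangle,
\qquad c_0=16d(2+\Delta)S^4.
\label{defsigma}
\end{equation}

\begin{theorem}
\label{thm:origin}
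Let $d\ge2$, $\Delta\ge0$ and $T>0$. Suppose that
\begin{equation}
\frac{4c_0}{\sigma_L^2L^d}\le T\le\frac12\sigma_L^2L^{d-2}.
\label{Trange}
\end{equation}
Then $\gamma_L(0)\ge\sigma_L^4/(64S^2)$.
\end{theorem}
This is a finite volume statement, proved in Section~\ref{sec:origin}. If
$\liminf_L\sigma_L>0$, then (\ref{Trange}) holds for large $L$, both at fixed
$T>0$ for $d\ge3$ and at $T=1/L$ for $d\ge2$. For the Heisenberg antiferromagnet
with $d\ge3$ and $S\ge1$, it is proved in ref.~\cite{DLS} that
$\liminf_L\sigma_L>0$ at all sufficiently low temperatures. For the XY model we
check this in Section~\ref{sec:origin}.

\begin{coro}
\label{coro:origin}
One has $\liminf_L\gamma_L(0)>0$ in each of the following cases:
\begin{itemize}
\item[{\rm(i)}] the Heisenberg antiferromagnet with $d\ge3$ and $S\ge1$, at every
sufficiently small fixed $T>0$;
\item[{\rm(ii)}] the XY model with $d\ge3$ and any $S$, at every sufficiently
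small fixed $T>0$;
\item[{\rm(iii)}] the XY model with $d\ge2$ and any $S$, at $T=1/L$.
\end{itemize}
\end{coro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gaussian domination with a twist}
\label{sec:GD}

The arguments of this section are those of refs.~\cite{FSS,DLS,FILS}, with a
rotation added on each bond. That reflection positivity can remove such rotations
is also the basis of Lieb's flux phase theorem \cite{Lieb}.

Cut $\Lambda$ into two halves $\Lambda_\pm$ by a pair of antipodal planes which
bisect bonds, and let $\vartheta$ be the reflection in these planes. At each site
choose a basis in which $S^1$ and $S^2$ are real and $S^3$ is imaginary. For an
operator $X$ acting in $\Lambda_+$, let $\Theta X$ be its complex conjugate,
transported to $\Lambda_-$ by $\vartheta$. The map $\Theta$ is antilinear and
multiplicative, and
\begin{equation}
\Theta\bS_x=\bS_{\vartheta x},\qquad\Theta S^3_x=-S^3_{\vartheta x},\qquad
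\Tr(X\,\Theta X')={\rm tr}\,X\;\overline{{\rm tr}\,X'},
\label{Theta}
\end{equation}
where tr is the trace over $\Lambda_+$.

\begin{lemma}
\label{lem:RP}
For tuples $\xi=(X,Y,C_1,\ldots,C_n)$ of operators acting in $\Lambda_+$, the
kernel
\begin{equation}
{\cal K}(\xi,\xi')=\Tr\Big[X\,(\Theta X')\exp\Big(Y+\Theta Y'
+\sum_jC_j\,\Theta C'_j\Big)\Big]
\end{equation}
is positive semidefinite.
\end{lemma}
\begin{proof}
The exponential is the limit, as $m\to\infty$, of
\[
\Big[e^{Y/m}\,\Theta(e^{Y'/m})\Big(1+\frac1m\sum_jC_j\,\Theta C'_j\Big)\Big]^m.
\]
Expand the product and use (\ref{Theta}). The trace becomes a finite sum
$\sum_\alpha w_\alpha(\xi)\overline{w_\alpha(\xi')}$, which is a positive
semidefinite kernel.
\end{proof}

For a field ${\bf f}:\Lambda\to{\mathbb R}^2$ define
$(D_\phi{\bf f})_{x,i}={\bf f}_x-R(\phi_i/L){\bf f}_{x+e_i}$, and let
${\cal L}_\phi=D_\phi^*D_\phi$ be the twisted Laplacian.

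\begin{pro}
\label{pro:GD}
For $T\ge0$, $\phi\in\TT$ and every ${\bf h}$ orthogonal to the kernel of
${\cal L}_\phi$,
\begin{equation}
F\Big[H(\phi)-\sum_x{\bf h}_x\cdot\bS_x\Big]\ge F_L(0)
-\frac12({\bf h},{\cal L}_\phi^{-1}{\bf h}).
\label{GD}
\end{equation}
In particular, $F_L(\phi)\ge F_L(0)$.
\end{pro}
\begin{proof}
By continuity we may take $T>0$. Assign a rigid motion
$u_b\bS=R_b\bS+{\bf v}_b$ of the plane to each bond $b=(x,x')$, and set
\[
H_u=\frac12\sum_b|\bS_x-u_b\bS_{x'}|^2-d\sum_x|\bS_x|^2
+\Delta\sum_bS^3_xS^3_{x'},\qquad Z(u)=\Tr e^{-H_u/T}.
\]
Here $|{\bf Y}|^2=(Y^1)^2+(Y^2)^2$. This expression is rotation invariant even if
$Y^1$ and $Y^2$ do not commute. Hence reversing the orientation of a bond only
replaces $u_b$ by $u_b^{-1}$. We claim that $Z(u)\le Z({\rm id})$.

Since $Z(u)\to0$ as $|{\bf v}|\to\infty$, the maximum of $Z$ is attained. Among
the maximizers choose one with the smallest number $N(u)$ of bonds with
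$u_b\ne{\rm id}$. Suppose that $N(u)>0$, and choose reflection planes which cut
such a bond. A cut bond $(x,\vartheta x)$ with $x\in\Lambda_+$ contributes
\[
\tfrac12|\bS_x|^2+\tfrac12\Theta|u_b\bS_x|^2-\bS_x\cdot\Theta(u_b\bS_x)
-\Delta S^3_x\,\Theta S^3_x
\]
to $H_u$. As $\Delta\ge0$, the operator $-H_u/T$ has the form of the exponent in
Lemma~\ref{lem:RP}. The Schwarz inequality gives $Z(u)^2\le Z(u^+)Z(u^-)$. Here
$u^\pm$ agrees with $u$ inside $\Lambda_\pm$, is reflection symmetric, and is the
identity on the cut bonds, because
$|u_b\bS_x-u_b\bS_{\vartheta x}|^2=|\bS_x-\bS_{\vartheta x}|^2$. Both $u^\pm$ are
therefore maximizers. But $N(u^+)+N(u^-)<2N(u)$, a contradiction. This proves the
claim.

Now take $R_b=R(\phi_i/L)$ on the bonds of direction $i$, and
${\bf v}=D_\phi{\cal L}_\phi^{-1}{\bf h}$. Then
\[
H_u=H(\phi)-\sum_x{\bf h}_x\cdot\bS_x+\frac12({\bf h},{\cal L}_\phi^{-1}{\bf h}),
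\]
while $H_{\rm id}=H(0)$.
\end{proof}

We need (\ref{GD}) in Fourier variables. Let $\Lambda^*$ be the dual lattice, with
$k_i\in(-\pi,\pi]$, and put
\begin{equation}
\epsilon(k)=2\sum_i(1-\cos k_i),\qquad
\kappa_k=\min_\pm\epsilon(k\pm\phi/L),\qquad\epsilon_\phi=\epsilon(\phi/L).
\end{equation}
If ${\mathbb R}^2$ is identified with ${\mathbb C}$, the symbol of
${\cal L}_\phi$ is $\epsilon(k+\phi/L)$. Since $|\phi_i|\le\pi$, the distance of
$k_i\pm\phi_i/L$ from $2\pi{\mathbb Z}$ is at least $|\phi_i|/L$ and at least
$|k_i|/2$. Therefore
\begin{equation}
{\cal L}_\phi\ge\epsilon_\phi,\qquad\kappa_k\ge|k|^2/\pi^2,\qquad
\lim_{L\to\infty}L^2\epsilon_\phi=|\phi|^2.
\label{kappabounds}
\end{equation}
The functions $f_k(x)=V^{-1/2}(\cos k\cdot x+\sin k\cdot x)$, $k\in\Lambda^*$,
form a real orthonormal basis. It diagonalizes every convolution with an even
symbol. Define
\begin{equation}
A_k=\sum_xf_k(x)S^1_x,\qquad B_k=\sum_xf_k(x)S^2_x.
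\end{equation}
The $A_k$ commute with each other, as do the $B_k$, and all have norm at most
$S\sqrt V$. For real $h_k$ and $h'_k$, Proposition~\ref{pro:GD} yields
\begin{equation}
F\Big[H(\phi)-\sum_kh_kA_k\Big]\ge F_L(0)-\sum_k\frac{h_k^2}{2\kappa_k},
\label{GD1}
\end{equation}
where $k=0$ is omitted if $\phi=0$, and, for $\phi\ne0$,
\begin{equation}
F\Big[H(\phi)-\sum_k(h_kA_k+h'_kB_k)\Big]\ge F_L(0)
-\frac{|h|^2+|h'|^2}{2\epsilon_\phi}.
\label{GD2}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A double commutator estimate without a gap}
\label{sec:DC}

The right-hand side of (\ref{GD1}) contains $F_L(0)$ rather than $F_L(\phi)$. So
we cannot differentiate at $h=0$, as in the usual derivation of infrared bounds.
The next proposition replaces that step. Its energy part is a version of the IMS
localization formula \cite{CFKS}.

\begin{pro}
\label{pro:DC}
Let $K$ be a self-adjoint matrix, and let $A_1,\ldots,A_n$ be mutually commuting
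self-adjoint matrices. Suppose that, for some $F_0$ and some $\kappa_\alpha>0$,
\begin{equation}
F\Big[K-\sum_\alpha h_\alpha A_\alpha\Big]\ge F_0
-\sum_\alpha\frac{h_\alpha^2}{2\kappa_\alpha}
\quad\mbox{for all }h\in{\mathbb R}^n.
\label{hyp}
\end{equation}
Let $\rho$ be any density matrix and $g_\alpha=\Tr\rho A_\alpha^2$. Then, for all
real $t_\alpha$ and all $\tau_\alpha>0$,
\begin{align}
\cF_K(\rho)-F_0\ge{}&\sum_\alpha\left[
\kappa_\alpha\Big(t_\alpha-\frac{t_\alpha^2}2\Big)g_\alpha
-\frac{\kappa_\alpha t_\alpha^2}{8\tau_\alpha}
-\frac T2\log(1+4\tau_\alpha g_\alpha)\right]\nonumber\\
&-\Tr\rho\,(e^{\cD}K-K),
\label{master}
\end{align}
where $\cD$ is the linear map
$\cD X=\frac12\sum_\alpha\tau_\alpha[A_\alpha,[X,A_\alpha]]$. Moreover,
\begin{equation}
\Vert e^{\cD}K-K\Vert\le\Vert\cD K\Vert,\qquad
\Vert e^{\cD}K-K-\cD K\Vert\le\tfrac12\Vert\cD^2K\Vert.
\label{Taylor}
\end{equation}
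\end{pro}
\begin{proof}
For $w\in{\mathbb R}^n$ put
\begin{equation}
M_w=\prod_\alpha(2\tau_\alpha/\pi)^{1/4}e^{-\tau_\alpha(w_\alpha-A_\alpha)^2},
\qquad p(w)=\Tr\rho M_w^2,\qquad\rho_w=\frac{M_w\rho M_w}{p(w)}.
\label{defM}
\end{equation}
Let $P_z$ be the joint eigenprojections of the $A_\alpha$, with eigenvalues
$z_\alpha$. On the range of $P_z$, the operator $M_w^2$ is the Gaussian density in
$w$ with mean $z$ and variances $1/(4\tau_\alpha)$. Thus $p$ is a probability
density, and
\begin{equation}
\int p(w)\,w_\alpha\Tr\rho_wA_\alpha\,dw=g_\alpha,\qquad
\int p(w)\,w_\alpha^2\,dw=g_\alpha+\frac1{4\tau_\alpha}.
\label{moments}
\end{equation}
Both $X\mapsto\int M_wXM_w\,dw$ and $e^{\cD}$ multiply $P_zXP_{z'}$ by
$\exp[-\frac12\sum_\alpha\tau_\alpha(z_\alpha-z'_\alpha)^2]$. Hence
\begin{equation}
\int p(w)\Tr\rho_wK\,dw=\Tr\rho\,e^{\cD}K.
\label{energy}
\end{equation}
In Appendix~\ref{app:entropy} we show that
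\begin{equation}
\cS(\rho)-\int p(w)\,\cS(\rho_w)\,dw\le
\frac12\sum_\alpha\log(1+4\tau_\alpha g_\alpha).
\label{entropy}
\end{equation}
Use $\rho_w$ as a trial state in (\ref{hyp}), with
$h_\alpha=\kappa_\alpha t_\alpha w_\alpha$. This gives
\[
\cF_K(\rho_w)\ge F_0+\sum_\alpha\kappa_\alpha
\Big(t_\alpha w_\alpha\Tr\rho_wA_\alpha-\frac12t_\alpha^2w_\alpha^2\Big).
\]
Integrate against $p$ and insert (\ref{moments})--(\ref{entropy}). The result is
(\ref{master}).

For $s\ge0$, the map $e^{s\cD}$ is the average of the conjugations by
$\exp(i\sum_\alpha\zeta_\alpha A_\alpha)$, where the $\zeta_\alpha$ are independent
centered Gaussians of variances $s\tau_\alpha$. So it does not increase the
operator norm, and Taylor's formula gives (\ref{Taylor}).
\end{proof}

\begin{lemma}
\label{lem:c0}
Let $A=\sum_xf(x)S^j_x$ with $j\in\{1,2\}$, $f$ real and $\sum_xf(x)^2=1$. Let $H$
have the form {\rm(\ref{Ham})}, with an arbitrary rotation on each bond. Then
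$\Vert[A,[H,A]]\Vert\le c_0$, with $c_0$ as in {\rm(\ref{defsigma})}.
\end{lemma}
\begin{proof}
The term of a bond $(x,x')$ has norm at most $(2+\Delta)S^2$. Its double
commutator with $A$ therefore has norm at most
$8(2+\Delta)S^4[f(x)^2+f(x')^2]$. Each site belongs to $2d$ bonds.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The free energy on the gauge torus}
\label{sec:torus}

Let $\rho_L$ be the Gibbs state of $H(\phi)$. It is invariant under translations
and under rotations about the third spin axis. We write
\begin{equation}
\delta_L=F_L(\phi)-F_L(0),\qquad g_k=\Tr\rho_LA_k^2=\Tr\rho_LB_k^2,
\end{equation}
and we let $\mu_L$ be the measure on the Brillouin zone with mass $g_k/V$ at each
$k\in\Lambda^*$. Its Fourier coefficients are $\Tr\rho_LS^1_0S^1_x$, and its total
mass is at most $S^2$.

We first show that the condensate cannot spread over the scales
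$1/L\ll|k|\ll1$. Then we estimate what it costs on the scale $|k|\sim1/L$.

\subsection{Intermediate wavelengths}

\begin{lemma}
\label{lem:tight}
Let $c_1=(1+4c_0)/8$. For all $T\ge0$, $\phi\in\TT$ and $M,\eta>0$,
\begin{equation}
\mu_L(M/L<|k|\le\eta)\le\frac1V\sum_{0<|k|\le\eta}
\left(\frac{4\pi^2T}{|k|^2}+\frac{4\pi c_1}{|k|}\right)
+\frac{4\pi^2}{M^2}\,\frac{\delta_L}{L^{d-2}}.
\label{tight}
\end{equation}
\end{lemma}
\begin{proof}
By (\ref{GD1}), Proposition~\ref{pro:DC} applies to $K=H(\phi)$, $F_0=F_L(0)$ and
any set of modes $A_k$ with $k\ne0$. Take $\rho=\rho_L$, $t_k=1$ and
$\tau_k=\kappa_k/(8T+\sqrt{\kappa_k})$. Use $\log(1+x)\le x$, the first bound in
(\ref{Taylor}) and Lemma~\ref{lem:c0}. Each mode then contributes at least
\[
\frac{\kappa_k}2g_k-\frac{\kappa_k}{8\tau_k}-2T\tau_kg_k-\frac{c_0\tau_k}2
\ge\frac{\kappa_k}4g_k-T-c_1\sqrt{\kappa_k}=:a_k.
\]
Selecting the modes with $a_k>0$, we obtain $\sum_{k\ne0}(a_k)_+\le\delta_L$. On
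the other hand,
\[
g_k\le\frac{4T}{\kappa_k}+\frac{4c_1}{\sqrt{\kappa_k}}+\frac{4(a_k)_+}{\kappa_k}.
\]
Sum over $M/L<|k|\le\eta$, and use $\kappa_k\ge|k|^2/\pi^2$.
\end{proof}

Under Assumption~\ref{ass}, the first term on the right of (\ref{tight}) is at
most $C(T\eta^{d-2}+\eta^{d-1})$, where $C$ is independent of $L$ and $\eta$. It
therefore tends to zero with $\eta$, uniformly in $L$.

\subsection{The longest wavelengths}

Here both spin components are needed to reach the optimal constant. They do not
commute, so we apply Proposition~\ref{pro:DC} twice.

\begin{lemma}
\label{lem:low}
Fix $\phi\in\TT\setminus\{0\}$ and $M>0$. Under Assumption~\ref{ass}, as
$L\to\infty$,
\begin{equation}
\frac{\delta_L}{L^{d-2}}\ge|\phi|^2\,\mu_L(|k|\le M/L)-o(1).
\label{low}
\end{equation}
\end{lemma}
\begin{proof}
Let $\cB=\{k\in\Lambda^*:|k|\le M/L\}$. Its cardinality $n$ is bounded
independently of $L$. In this proof all sums over modes run over $\cB$, and in both
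applications of Proposition~\ref{pro:DC} we take $t_k=1$ and $\tau_k=1/L$. Put
\[
r_L=n\left[\frac{\epsilon_\phi L}8+\frac T2\log(1+4S^2V)+\frac{c_0+1}{2L}\right].
\]
Then $r_L=O(L^{-1}+T\log L)$, which is $o(L^{d-2})$ by Assumption~\ref{ass}.

Fix real numbers $h'_k$. By (\ref{GD2}), the hypothesis (\ref{hyp}) holds for the
family $A_k$, with
\[
K=H(\phi)-\sum_kh'_kB_k,\qquad\kappa_\alpha=\epsilon_\phi,\qquad
F_0=F_L(0)-\frac{|h'|^2}{2\epsilon_\phi}.
\]
Since $\cB=-\cB$, one has $\sum_kf_k(x)^2=n/V$. Together with
$[S^1,[S^1,S^2]]=S^2$, where the superscripts label components, this gives
\[
e^{\cD}B_k=\lambda B_k,\qquad\lambda=e^{-n/(2LV)}.
\]
Insert this in (\ref{master}), and bound $e^{\cD}H(\phi)-H(\phi)$ by
(\ref{Taylor}) and Lemma~\ref{lem:c0}. For every density matrix $\rho$ we find
\begin{equation}
\cF_{K'}(\rho)-\lambda\sum_kh'_k\Tr\rho B_k\ge F_L(0)-r_L
-\frac{|h'|^2}{2\epsilon_\phi},\qquad
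K'=H(\phi)-\frac{\epsilon_\phi}2\sum_kA_k^2.
\label{step1}
\end{equation}
Since $h'$ is arbitrary, (\ref{step1}) is the hypothesis (\ref{hyp}) for $K'$ and
the family $B_k$, with $\kappa_\alpha=\lambda^2\epsilon_\phi$ and
$F_0=F_L(0)-r_L$.

To use it we need the double commutators of $K'$. From $|f_k|\le\sqrt{2/V}$ we get
$\Vert[B_l,A_k]\Vert\le S$ and $\Vert[B_l,[B_l,A_k]]\Vert\le S\sqrt{2/V}$. Hence
\[
\Vert[B_l,[A_k^2,B_l]]\Vert\le2\Vert[B_l,A_k]\Vert^2
+2\Vert A_k\Vert\,\Vert[B_l,[B_l,A_k]]\Vert\le5S^2.
\]
As $n\epsilon_\phi\to0$, it follows that $\Vert[B_l,[K',B_l]]\Vert\le c_0+1$ for
large $L$. A second application of Proposition~\ref{pro:DC}, now with
$\rho=\rho_L$, gives
\[
\cF_{K'}(\rho_L)-F_L(0)+r_L\ge\frac{\lambda^2\epsilon_\phi}2\sum_kg_k-r_L.
\]
But $\cF_{K'}(\rho_L)=F_L(\phi)-\frac12\epsilon_\phi\sum_kg_k$. Therefore
\[
\delta_L\ge\frac{1+\lambda^2}2\,\epsilon_\phi V\mu_L(\cB)-2r_L.
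\]
Now (\ref{low}) follows from $\lambda\to1$, $L^2\epsilon_\phi\to|\phi|^2$ and
$\mu_L(\cB)\le S^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proofmain}

Choose a sequence of sizes along which $\delta_L/L^{d-2}$ converges to its lower
limit $\ell$. We may suppose $\ell<\infty$. Passing to a subsequence, $\rho_L$
converges on local observables to a state $\omega$ on ${\mathbb Z}^d$. This state
is invariant under translations and under rotations about the third axis.

We claim that $\omega\in\cG_T$. Since $\Vert H(\phi)-H(0)\Vert=O(V/L)$, we have
$\cF_{H(0)}(\rho_L)\le F_L(0)+o(V)$. The energy per site of $\rho_L$ converges to
that of $\omega$. By subadditivity of the entropy and translation invariance,
\[
\limsup_L\frac{\cS(\rho_L)}V\le\frac{\cS(\omega|_Q)}{|Q|}
\]
for every fixed cube $Q$. So the upper limit on the left is at most the entropy
density of $\omega$. The free energy density of $\omega$ is thus at most
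$\lim_LF_L(0)/V$, which proves the claim.

The measures $\mu_L$ converge weakly to the measure $\mu$ whose Fourier
coefficients are $\omega(S^1_0S^1_x)$. By (\ref{defn0}) and rotation invariance,
\begin{equation}
n_0(\omega)=2\mu(\{0\}).
\label{atom}
\end{equation}
For each $\eta>0$, weak convergence gives
$\liminf_L\mu_L(|k|<\eta)\ge\mu(\{0\})$. Combine this with
Lemma~\ref{lem:tight} and let $\eta\to0$. We obtain
\[
\liminf_L\mu_L(|k|\le M/L)\ge\frac12n_0(\omega)-\frac{4\pi^2\ell}{M^2}.
\]
Lemma~\ref{lem:low} then yields
\[
\ell\ge|\phi|^2\left(\frac12n_0(\omega)-\frac{4\pi^2\ell}{M^2}\right).
\]
Letting $M\to\infty$, we conclude that
$\rho_s(T,\phi)=2\ell/|\phi|^2\ge n_0(\omega)\ge n_0(T)$.~\rule{2mm}{2mm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The condensate density of the XY model}
\label{sec:XY}

In this section we prove Theorem~\ref{thm:XY}. We take $\Delta=0$ and write
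$H=H(0)$. We may suppose that the right-hand side of (\ref{XYbound}) is positive.

Let $\omega\in\cG_T$. Restrict $\omega$ to a cube of side $L$, and regard the result
as a state on $\Lambda$. Average it over the translations of $\Lambda$, the
permutations of the lattice axes and the rotations about the third spin axis. In
this section $\rho_L$ denotes this averaged state, and $g_k$ and $\mu_L$ are defined
from it as before. By concavity of the entropy,
\begin{equation}
\cF_H(\rho_L)\le F_L(0)+o(V).
\label{almost}
\end{equation}
The states $\rho_L$ converge locally to the average $\bar\omega$ of $\omega$ over
the permutations and rotations, and $n_0(\bar\omega)=n_0(\omega)$. The weak limit
$\mu$ of $\mu_L$ therefore satisfies (\ref{atom}).

Put
\[
E_1=\bar\omega(S^1_0S^1_{e_1})=\bar\omega(S^2_0S^2_{e_1}),\qquad
E_3=\bar\omega(S^3_0S^3_{e_1}).
\]
The energy per site is $-2dE_1$. We need the two inequalities
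\begin{equation}
E_1\ge E_*:=\frac{S^2}2-\frac T{2d}\log(2S+1),\qquad-E_3\le E_1.
\label{EE}
\end{equation}
The first follows from (\ref{almost}), because the product state polarized along
the first axis shows $F_L(0)\le-dS^2V$. For the second, rotate the spins about the
first axis by $\pi/2$ on one sublattice and by $-\pi/2$ on the other. This leaves
the entropy unchanged, and changes the limiting energy per site to $-d(E_1-E_3)$.
By (\ref{almost}), this cannot be less than $-2dE_1$. Note also that our
supposition on (\ref{XYbound}) implies $2E_*>0.471S$, so that $\sqrt{E_*}>1/3$.

A direct computation gives
\[
[A_k,[H,A_k]]=\sum_{(x,x')}\left\{[f_k(x)^2+f_k(x')^2]S^2_xS^2_{x'}
-2f_k(x)f_k(x')S^3_xS^3_{x'}\right\},
\]
where the sum is over bonds. The expectation in $\rho_L$ is
$2d[E_1-E_3y(k)]+o(1)$, uniformly in $k$. By (\ref{EE}),
\begin{equation}
\Tr\rho_L[A_k,[H,A_k]]\le c(k)+o(1),\qquad c(k):=2dE_1[1+y(k)],
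\quad\mbox{if }y(k)\ge0.
\label{ck}
\end{equation}

Let $\psi\ge0$ be an even continuous function on the Brillouin zone, which
vanishes near $k=0$ and wherever $y<0$. Put $\nu=\frac12(T^2+\epsilon c)^{-1/2}$ on
its support. Apply Proposition~\ref{pro:DC} to $K=H$ and the modes with
$\psi(k)>0$. By (\ref{GD1}) we may take $\kappa_k=\epsilon(k)$. With a small
parameter $\theta>0$, choose
\[
\tau_k=\theta\psi\nu,\qquad t_k=\theta\psi\,\frac{1+2T\nu}{\epsilon},
\qquad\mbox{so that}\quad\epsilon t_k-2T\tau_k=\theta\psi.
\]
In position space,
\[
\cD X=\frac12\sum_{x,x'}\Gamma(x,x')[S^1_x,[X,S^1_{x'}]],\qquad
\Gamma(x,x')=\sum_k\tau_kf_k(x)f_k(x'),
\]
and $|\Gamma(x,x')|\le\max_k\tau_k$. This map preserves the support of each bond
term of $H$. Hence $\Vert\cD^2H\Vert\le C\theta^2V$, with $C$ independent of $L$
and $\theta$.

Use $\log(1+x)\le x$, the second bound in (\ref{Taylor}), (\ref{almost}) and
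(\ref{ck}) in (\ref{master}). Dividing by $V$ and letting $L\to\infty$, we obtain
\[
0\ge\theta\int\psi\,d\mu-\theta\int\psi
\left[\frac{(1+2T\nu)^2}{8\epsilon\nu}+\frac{\nu c}2\right]dk-O(\theta^2).
\]
With our choice of $\nu$, the square bracket equals
\[
\frac{T+\sqrt{T^2+\epsilon c}}{2\epsilon}
\le\frac T\epsilon+\frac12\sqrt{\frac c\epsilon}.
\]
Divide by $\theta$ and let $\theta\to0$. Then let $\psi$ increase to $y_+$ on
$k\ne0$. Since $\epsilon=2d(1-y)$, the result is
\begin{equation}
\int_{k\ne0}y_+\,d\mu\le\frac T{2d}\int\frac{y_+}{1-y}\,dk+\frac12I_d\sqrt{E_1},
\qquad I_d:=\int y_+\sqrt{\frac{1+y}{1-y}}\,dk.
\label{IR}
\end{equation}

On the other hand, we have the sum rule
\[
E_1=\int y\,d\mu\le\frac12n_0(\omega)+\int_{k\ne0}y_+\,d\mu.
\]
Therefore
\[
n_0(\omega)\ge2E_1-I_d\sqrt{E_1}-\frac Td\int\frac{y_+}{1-y}\,dk.
\]
In Appendix~\ref{app:I} we show that $I_d<0.665$. Since $\sqrt{E_*}>1/3>I_d/4$, the
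function $2E-I_d\sqrt E$ increases for $E\ge E_*$. We may thus replace $E_1$ by
$E_*$. Using $\sqrt{E_*}\le S/\sqrt2$, we arrive at
\[
n_0(\omega)\ge S^2-\frac{I_dS}{\sqrt2}-K_dT\ge S(S-0.471)-K_dT.
\]
This proves Theorem~\ref{thm:XY}. Together with Theorem~\ref{thm:main}, it gives
Corollary~\ref{coro:SF}.~\rule{2mm}{2mm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The stiffness at zero twist}
\label{sec:origin}

The idea is to work with a twist of size $(T/L^{d-2})^{1/2}$. If $\gamma_L(0)$
were small, such a twist would hardly change the partition function, and the
long-range order would survive it. Proposition~\ref{pro:DC} then shows that the
twist is expensive after all. The transfer of order to the twisted system, in
Lemma~\ref{lem:TY}, is the argument of Tomboulis and Yaffe \cite{TY}.

\subsection{Comparison of twisted and untwisted states}

Let $T>0$, and twist by the angle $\varphi$ in the first direction. Label the
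first coordinate by $1\le x_1\le L$, and rotate each $\bS_x$ by the angle
$\varphi x_1/L$. This unitary transformation takes $H(\varphi e_1)$ to a
Hamiltonian $\tilde H(\varphi)$, in which the whole twist sits on the bonds from
$x_1=L$ to $x_1=1$. Let $\langle\cdots\rangle_\varphi$ be its Gibbs expectation,
and put
\begin{equation}
r(\varphi)=\frac{\Tr e^{-\tilde H(\varphi)/T}}{\Tr e^{-\tilde H(0)/T}}
=e^{-[F_L(\varphi e_1)-F_L(0)]/T}.
\end{equation}
With $\Lambda_+=\{1\le x_1\le L/2\}$, define
\[
A=(V/2)^{-1/2}\sum_{x\in\Lambda_+}S^1_x,\qquad
g(\varphi)=\langle A^2\rangle_\varphi.
\]

\begin{lemma}
\label{lem:TY}
For all real $\varphi$,
\begin{equation}
1-r(\varphi)\le\frac{\varphi^2L^{d-2}}{2T}\,\gamma_L(0),
\label{posdef}
\end{equation}
and
\begin{equation}
|r(\varphi)g(\varphi)-g(0)|^2\le S^2V\,g(0)\,[1-r(\varphi)].
\label{transfer}
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:RP} to the decomposition of $-\tilde H(0)/T$ across the two
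boundaries of $\Lambda_+$. On the twisted bonds, replace the operators
$C=T^{-1/2}\bS_x$ by $T^{-1/2}R(\varphi)\bS_x$ in the first tuple, and by
$T^{-1/2}R(\varphi')\bS_x$ in the second. Since
\[
R(\varphi)\bS_x\cdot\Theta\big(R(\varphi')\bS_x\big)
=\bS_{\vartheta x}\cdot R(\varphi-\varphi')\bS_x,
\]
the exponent becomes $-\tilde H(\varphi-\varphi')/T$. Hence there are vectors
$v(X,\varphi)$ in a Hilbert space, indexed by the operators $X$ in $\Lambda_+$ and
the angles, such that
\begin{equation}
\big(v(X,\varphi),v(X',\varphi')\big)
=r(\varphi-\varphi')\,\langle X\,\Theta X'\rangle_{\varphi-\varphi'}.
\label{Gram}
\end{equation}

Taking $X=X'=1$, we see that the smooth, real, $2\pi$-periodic function $r$ is
positive definite. So $r(\varphi)=\sum_mp_m\cos m\varphi$, with $p_m\ge0$ and
$\sum_mp_m=1$.\footnote{In the path integral for bosons, $m$ is the winding number
\cite{PC}.} It follows that
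\[
1-r(\varphi)\le\frac{\varphi^2}2\sum_mm^2p_m=-\frac{\varphi^2}2r''(0).
\]
Since $r'(0)=0$, we have $-r''(0)=L^{d-2}\gamma_L(0)/T$. This is (\ref{posdef}).

By (\ref{Gram}), the left-hand side of (\ref{transfer}) is the squared modulus of
the inner product of $v(A^2,0)$ with $v(1,-\varphi)-v(1,0)$. The squared norm of
the second vector is $2[1-r(\varphi)]$. That of the first is
\[
\langle A^2(\Theta A)^2\rangle_0\le\Vert A\Vert^2g(0)\le\tfrac12S^2Vg(0),
\]
because $A$ and $\Theta A$ commute. The Schwarz inequality gives (\ref{transfer}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:origin}}

Write $\sigma=\sigma_L$, and choose $\varphi>0$ by
\begin{equation}
\varphi^2=\frac{16T}{\sigma^2L^{d-2}}.
\label{choice}
\end{equation}
By (\ref{Trange}), $\varphi^2\le8<\pi^2$. We claim that
\begin{equation}
1-r(\varphi)>\frac{\sigma^2}{8S^2}.
\label{claim}
\end{equation}
By (\ref{posdef}) and (\ref{choice}), this gives
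$8\gamma_L(0)/\sigma^2\ge\sigma^2/(8S^2)$, which is the theorem.

Suppose that (\ref{claim}) fails. Since $\sigma\le S$, we then have
$r(\varphi)\ge7/8$, that is,
\begin{equation}
F_L(\varphi e_1)-F_L(0)\le T\log\frac87<0.14\,T.
\label{upper}
\end{equation}
From $\sum_xS^1_x=(V/2)^{1/2}(A+\Theta A)$ and translation invariance of the
untwisted state, we get $g(0)\ge\sigma^2V/2$. The right-hand side of
(\ref{transfer}) is therefore at most $g(0)^2/4$. Since $r\le1$, this implies
\begin{equation}
g:=g(\varphi)\ge r(\varphi)g(\varphi)\ge\frac12g(0)\ge\frac14\sigma^2V.
\label{glower}
\end{equation}

Put $\kappa=2[1-\cos(\varphi/L)]$. In the original gauge, $A$ has the form
$\sum_x{\bf f}_x\cdot\bS_x$ with $\sum_x|{\bf f}_x|^2=1$. Proposition~\ref{pro:GD}
and (\ref{kappabounds}) therefore give
\[
F[\tilde H(\varphi)-hA]\ge F_L(0)-\frac{h^2}{2\kappa}\quad\mbox{for all real }h.
\]
Apply Proposition~\ref{pro:DC} to the single operator $A$ and the Gibbs state of
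$\tilde H(\varphi)$, with $t=1$ and $\tau=3/(4g)$. By Lemma~\ref{lem:c0},
\begin{equation}
F_L(\varphi e_1)-F_L(0)\ge\frac{\kappa g}3-T\log2-\frac{3c_0}{8g}.
\label{lower}
\end{equation}
As $(\varphi/L)^2\le1/2$, we have $\kappa\ge0.95\,\varphi^2/L^2$. With
(\ref{choice}) and (\ref{glower}), this gives $\kappa g\ge3.8\,T$. By
(\ref{Trange}) and (\ref{glower}), the last term of (\ref{lower}) is at most
$3T/8$. So the right-hand side of (\ref{lower}) exceeds $0.19\,T$, in
contradiction with (\ref{upper}).~\rule{2mm}{2mm}

\subsection{Proof of Corollary~\ref{coro:origin}}

By Theorem~\ref{thm:origin}, it suffices to show that $\liminf_L\sigma_L>0$. In
case (i), this is the theorem of Dyson, Lieb and Simon quoted in
Section~\ref{sec:model}.

In cases (ii) and (iii), apply Lemma~\ref{lem:tight} with $\phi=0$ and $M=1$. Then
$\delta_L=0$, and the set $|k|\le M/L$ contains only the origin, where
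$\mu_L(\{0\})=\sigma_L^2$. The sum in (\ref{tight}) tends to zero when first
$L\to\infty$ and then $\eta\to0$. This is true also for $d=2$ and $T=1/L$, where
its thermal part is $O(L^{-1}\log L)$.

Along any subsequence on which the Gibbs states converge locally to a state
$\omega$, we therefore have $\liminf_L2\sigma_L^2\ge n_0(\omega)$. In case (ii),
$\omega\in\cG_T$ by the argument of Section~\ref{sec:proofmain}. In case (iii),
$\omega\in\cG_0$, because the mean energy exceeds the ground state energy by at
most $TV\log(2S+1)=o(V)$. Theorem~\ref{thm:XY} now gives
$\liminf_L\sigma_L>0$.~\rule{2mm}{2mm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The entropy cost of the measurement}
\label{app:entropy}

We prove (\ref{entropy}). Its left-hand side is Groenewold's information gain
\cite{Groenewold}, and the bound is the capacity formula for a Gaussian channel.

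For non-negative matrices let $D(X\Vert Y)=\Tr X(\log X-\log Y)$. This function is
jointly convex \cite{Lindblad} and homogeneous of degree one. Hence
\begin{equation}
D\Big(\sum_zX_z\Big\Vert\sum_zY_z\Big)\le\sum_zD(X_z\Vert Y_z).
\label{subadd}
\end{equation}
In the notation of (\ref{defM}), put
\[
\hat\rho_w=\frac{\rho^{1/2}M_w^2\rho^{1/2}}{p(w)},\qquad
\varrho_z=\rho^{1/2}P_z\rho^{1/2},\qquad\pi_z=\Tr\varrho_z.
\]
The matrices $\hat\rho_w$ and $\rho_w$ have the same spectrum, and
$\int p(w)\hat\rho_w\,dw=\rho$. So the left-hand side of (\ref{entropy}) equals
$\int p(w)D(\hat\rho_w\Vert\rho)\,dw$.

Let $q_z$ be the Gaussian density on ${\mathbb R}^n$ with mean $z$ and variances
$1/(4\tau_\alpha)$. Let $q_*$ be the centered Gaussian density with variances
$g_\alpha+1/(4\tau_\alpha)$. Since
$p(w)\hat\rho_w=\sum_zq_z(w)\varrho_z$ and $\rho=\sum_z\varrho_z$, the inequality
(\ref{subadd}) gives
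\[
p\log\frac p{q_*}+p\,D(\hat\rho_w\Vert\rho)=D(p\hat\rho_w\Vert q_*\rho)
\le\sum_z\pi_z\,q_z\log\frac{q_z}{q_*}.
\]
Integrate over $w$. The first term on the left has a non-negative integral, by
Jensen's inequality. On the right,
\[
\int q_z\log\frac{q_z}{q_*}\,dw=\frac12\sum_\alpha\left[
\log(1+4\tau_\alpha g_\alpha)
+\frac{z_\alpha^2-g_\alpha}{g_\alpha+1/(4\tau_\alpha)}\right].
\]
The last fraction averages to zero, because $\sum_z\pi_zz_\alpha^2=g_\alpha$. This
proves (\ref{entropy}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimate of the integral $I_d$}
\label{app:I}

The integral $I_d$ of (\ref{IR}) is the one in ref.~\cite{KLS}. We bound it here
without numerical integration.

The function $y_+\sqrt{(1+y)/(1-y)}$ is convex on $[-1,1)$. Indeed, it vanishes for
$y\le0$, and for $y\ge0$ it equals $y(1+y)(1-y^2)^{-1/2}$, whose Taylor
coefficients are non-negative. Moreover, $y(k)$ is the average of
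$(\cos k_i+\cos k_j)/2$ over the pairs $i<j$. Jensen's inequality therefore gives
$I_d\le I_2$.

For $d=2$, the variable $y$ has the law of $\cos u\cos v$, with $u$ and $v$
independent and uniform. This law is symmetric, with ${\mathbb E}|y|=4/\pi^2$ and
${\mathbb E}y^2=1/4$. Hence
\begin{equation}
I_2={\mathbb E}\frac{|y|}{\sqrt{1-y^2}}
-\frac12{\mathbb E}\frac{|y|-y^2}{\sqrt{1-y^2}}
\le{\mathbb E}\frac{|y|}{\sqrt{1-y^2}}-\frac2{\pi^2}+\frac18.
\end{equation}
Integrating first over $u$, we find
\[
{\mathbb E}\frac{|y|}{\sqrt{1-y^2}}
=\frac4{\pi^2}\int_0^{\pi/2}{\rm artanh}(\cos v)\,dv
=\frac4{\pi^2}\int_0^{\pi/2}\log\cot\frac v2\,dv=\frac{8G}{\pi^2},
\]
where $G=0.91596\ldots$ is Catalan's constant. Consequently
\begin{equation}
I_d\le\frac{8G-2}{\pi^2}+\frac18<0.665.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
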